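\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Sharp Hessian estimates]{Sharp Hessian estimates for special Lagrangian equations with critical and supercritical phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hessian of a solution to the special Lagrangian equation with critical or supercritical phase is bounded in the interior by the exponential of the first power of the gradient, in every dimension $n\geq3$. The dependence on the gradient and on the phase is optimal.
\end{abstract}
\maketitle

\section{Introduction}

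In this paper, we find the optimal form of the interior Hessian estimate for the special Lagrangian equation
\begin{equation}
\sum_{i=1}^{n}\arctan\lambda_i=\Theta \label{sLag}
\end{equation}
with $|\Theta|\geq(n-2)\pi/2$ and $n\geq3$. Here $\lambda_1\geq\cdots\geq\lambda_n$ are the eigenvalues of $D^2u$.

By the work of Harvey and Lawson [HL], equation (\ref{sLag}) says that the gradient graph $\mathfrak M=\{(x,Du(x))\}$ is a minimal submanifold of $\mathbb R^n\times\mathbb R^n$. The phase $|\Theta|=(n-2)\pi/2$ is called critical, and larger phases supercritical. For $n=3$ the critical equation is $\sigma_2(D^2u)=1$. We measure the phase by
\[
\omega=\frac{n\pi}{2}-|\Theta|\in(0,\pi],
\]
so that $\omega=\pi$ is the critical case. Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq3$ and $|\Theta|\geq(n-2)\pi/2$. Every smooth solution $u$ of (\ref{sLag}) on $B_R(0)\subset\mathbb R^n$ satisfies
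\begin{equation}
|D^2u(0)|\leq\frac{C(n)}{\omega}\exp\Big[C(n)\,\omega\sup_{B_R(0)}|Du|/R\Big]. \label{est}
\end{equation}
In particular, uniformly in the phase,
\begin{equation}
|D^2u(0)|\leq C(n)\exp\Big[C(n)\sup_{B_R(0)}|Du|/R\Big]. \label{est2}
\end{equation}
\end{theorem}

Apart from the value of $C(n)$, estimate (\ref{est}) cannot be improved for any of these dimensions or phases.

\begin{theorem}\label{sharp}
Let $n\geq3$, $(n-2)\pi/2\leq|\Theta|<n\pi/2$, and $T\geq1$. There is a smooth solution of (\ref{sLag}) on $B_1(0)$ with
\[
\sup_{B_1(0)}|Du|\leq C(n)\frac{T}{\omega}\qquad\text{and}\qquad|D^2u(0)|\geq\frac{e^{T}}{\omega}.
\]
\end{theorem}

The construction behind Theorem \ref{sharp} is due to Mooney and Shankar [MSh]; we only keep track of $\omega$. For $|\Theta|<(n-2)\pi/2$ there is no Hessian estimate at all, by the examples of Nadirashvili--Vl\u{a}du\c{t} [NV] and Wang--Yuan [WdY1].

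For the phases in Theorem \ref{main}, Warren and Yuan [WY3] proved the gradient estimate $\sup_{B_1}|Du|\leq C(n)(\osc_{B_3}u+1)$. Together with (\ref{est}) and scaling, it gives a bound in terms of the potential,
\[
|D^2u(0)|\leq\frac{C(n)}{\omega}\exp\Big[C(n)\,\omega\osc_{B_R(0)}u/R^2\Big],
\]
which is again optimal by Theorem \ref{sharp}.

The model for (\ref{est2}) is the gradient estimate of Bombieri--De Giorgi--Miranda [BDM] for minimal graphs of codimension one, whose linear exponent is sharp by Finn's example [F]. For (\ref{sLag}) with $n=2$, Hessian bounds go back to Heinz [H], and a linear exponent was reached in [WY2]. For $n=3$, write $M=\sup_{B_R}|Du|/R$. Warren and Yuan obtained the bound $C\exp(CM^3)$ at the critical phase [WY1]. For larger phases they obtained $C\exp(C(\Theta)M^7)$, and $C\exp(C\exp(CM^3))$ uniformly in $\Theta$ [WY3]. Convex solutions in all dimensions were treated by Chen--Warren--Yuan [CWY]. Wang and Yuan [WdY2] covered all $n\geq3$ and $|\Theta|\geq(n-2)\pi/2$, with the bound $C\exp(CM^{2n-2})$, and $C\exp(CM^{2n-4})$ at the critical phase. Proofs by compactness, which give no explicit bound, were found by Li [L] for supercritical phases and by Shankar [S].

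Closest to Theorem \ref{main}, besides [WdY2], are two works that rotate $\mathfrak M$ into a graph of bounded slope and use the weak Harnack inequality. Ding [D] obtained the exponent $M^n$ under a convexity type condition, and treated supercritical phases by the same method. (An earlier version of [D] announced a linear exponent in these two cases.) Mooney and Shankar [MSh] obtained a linear exponent for a class of semiconvex solutions with subcritical phase. The rotation needs a one-sided bound on the Hessian, and the one supplied by the equation degenerates as $|\Theta|$ decreases to $(n-2)\pi/2$. Mooney and Shankar asked whether the linear exponent holds at the critical phase. Theorem \ref{main} shows that it does.

The idea of the proof is as follows. If (\ref{est}) fails badly, then on a portion of $\mathfrak M$ of definite volume, the first $k$ eigenvalues are exponentially larger than the others, for some $k$. A Jacobi inequality of the type in [WY1], [WdY2], proved here for several eigenvalues at once and with a remainder term, controls the energy of their logarithms. There are two cases. If $k\geq n-2$ and the phase is exponentially close to critical, we compress this portion vertically. It stays almost calibrated, while its volume becomes small. In all other cases, the remainder term makes the span of the first $k$ eigenvectors almost parallel. We then slide a test function in a fixed vertical direction until it leaves $\mathfrak M$, and find again that the volume is small. The cost of sliding is linear in the distance, because the energy of the coordinates $x$ on a unit ball of $\mathfrak M$ is bounded independently of $u$. In both cases a De Giorgi iteration turns small volume into negligible volume, which is a contradiction. No rotation or Poincar\'e inequality is used.

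\medskip
\textbf{Notation.} Subscripts on $u$ denote partial derivatives, $|D^2u|$ is the operator norm, and $B_r=B_r(0)\subset\mathbb R^n$. Replacing $u$ by $-u$, we always assume $\Theta>0$. We set
\[
\alpha_i=\arccot\lambda_i\in(0,\pi),\qquad b_i=\ln\frac{\omega}{\alpha_i},\qquad\delta=\pi-\omega,\qquad\vartheta=\delta+\alpha_{n-2}.
\]
Thus $\alpha_1\leq\cdots\leq\alpha_n$, and (\ref{sLag}) reads $\sum\alpha_i=\omega$. At a point where $D^2u=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$, the second fundamental form of $\mathfrak M$ is
\[
h_{ijl}=\sin\alpha_i\sin\alpha_j\sin\alpha_l\,u_{ijl}.
\]
For a square matrix $X$, define $\sigma_k(X)$ by $\det(I+tX)=\sum t^k\sigma_k(X)$, and let $\sigma_k=\sigma_k(D^2u)$. The letters $C$ and $c$ stand for positive constants that depend on $n$ alone.

\section{Preliminaries}

Throughout this section, $u$ is a smooth solution of (\ref{sLag}) on a ball, with $n\geq3$ and $\Theta\geq(n-2)\pi/2$. We identify $\mathfrak M$ with this ball. The induced metric is $g=I+(D^2u)^2$, its volume element is $dv_g=V\,dx$, and $|E|_g$ is the volume of $E$. The eigenvalues of $g^{-1}$ are $\sin^2\alpha_i\leq\omega^2$. Since $\mathfrak M$ is minimal,
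\begin{equation}
\Delta_g=\frac1V\sum_{i,j}\partial_i(Vg^{ij}\partial_j)=\sum_{i,j}g^{ij}\partial_{ij},\qquad\Delta_gDu=0,\qquad\sum_jh_{jjl}=0. \label{min}
\end{equation}
The equation gives $\alpha_{n-1}+\alpha_n\leq\pi-\vartheta$, so $\lambda_{n-1}\geq|\lambda_n|$. Hence
\begin{equation}
|D^2u|=\lambda_1\leq e^{b_1}/\omega,\qquad\text{and also}\qquad0<b_n\leq\ln n. \label{basic}
\end{equation}

\subsection{Jacobi inequality}

Call a point \emph{regular} if the multiplicities of the $\lambda_i$ are constant near it, and $\alpha_{n-1}-\delta$ either is nonzero there or vanishes identically nearby. The regular points form an open set of full measure. Indeed, $u$ is analytic [M], and the number of distinct eigenvalues is the rank of the analytic matrix $(\tr(D^2u)^{i+j})_{0\leq i,j<n}$. This rank is maximal on an open set of full measure. On that set the multiplicities are locally constant, and the eigenvalues and eigenprojections are analytic.

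The first lemma is essentially [WY1, Lemma 2.1], written in terms of the angles.

\begin{lemma}\label{angles}
Suppose that $D^2u$ is diagonal at a regular point $p$. Then at $p$ we have $h_{ijl}=0$ whenever $i\neq j$ and $\alpha_i=\alpha_j$, and
\begin{equation}
|\nabla_g\alpha_i|^2=\sum_lh_{iil}^2,\qquad\Delta_g\alpha_i=-2\sum_{j:\,\alpha_j\neq\alpha_i}\cot(\alpha_j-\alpha_i)\sum_lh_{ijl}^2. \label{lapalpha}
\end{equation}
If $\alpha_k<\alpha_{k+1}$, the orthogonal projection $\Pi$ of $\mathbb R^n$ onto the span of the first $k$ eigenvectors satisfies at $p$
\begin{equation}
|\nabla_g\Pi|^2=2\sum_{i\leq k<j}\sum_l\frac{h_{ijl}^2}{\sin^2(\alpha_j-\alpha_i)}. \label{gradPi}
\end{equation}
\end{lemma}

\begin{proof}
Extend the $i$-th coordinate vector at $p$ to a smooth unit field $E$ with $(D^2u)E=\lambda_iE$. Differentiation gives $\partial_l\lambda_i=\langle(D^2u_l)E,E\rangle$ near $p$, and $(\lambda_i-\lambda_j)\partial_lE^j=u_{ijl}$ at $p$ for $j\neq i$. This proves the first assertion, and shows that at $p$
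\[
\partial_l\lambda_i=u_{iil},\qquad\partial_{ll}\lambda_i=u_{iill}+2\sum_{j:\,\lambda_j\neq\lambda_i}\frac{u_{ijl}^2}{\lambda_i-\lambda_j}.
\]
Differentiating $\Delta_gu_i=0$ in $x_i$, we get
\[
\Delta_gu_{ii}=\sum_{j,l}g^{jj}g^{ll}(\lambda_j+\lambda_l)u_{ijl}^2=2(1+\lambda_i^2)\sum_{j,l}\lambda_jh_{ijl}^2.
\]
Therefore
\[
\frac{\Delta_g\lambda_i}{1+\lambda_i^2}=2\lambda_i\sum_lh_{iil}^2+2\sum_{j:\,\lambda_j\neq\lambda_i}\frac{1+\lambda_i\lambda_j}{\lambda_i-\lambda_j}\sum_lh_{ijl}^2.
\]
The last fraction equals $\cot(\alpha_j-\alpha_i)$, and the chain rule yields (\ref{lapalpha}). Finally, differentiate $\Pi^2=\Pi$ and $\Pi\,D^2u=D^2u\,\Pi$. The only nonzero entries of $\partial_l\Pi$ at $p$ are $\partial_l\Pi_{ij}=\partial_l\Pi_{ji}=u_{ijl}/(\lambda_i-\lambda_j)$ with $i\leq k<j$. Since $(\lambda_i-\lambda_j)\sin\alpha_i\sin\alpha_j=\sin(\alpha_j-\alpha_i)$, we obtain (\ref{gradPi}).
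\end{proof}

Wang and Yuan [WdY2, Lemma 2.3] proved a Jacobi inequality for a sum over the first $m$ eigenvalues, at points where these coincide. We need one that holds whatever their relative sizes, and that has a remainder term.

\begin{lemma}\label{jacobi}
Let $p$ be a regular point at which $D^2u$ is diagonal. Suppose that $1\leq m\leq n-2$, or that $m=n-1$ and $\alpha_{n-1}(p)<\delta$. Then $w_m=b_1+\cdots+b_m$ satisfies at $p$
\begin{equation}
\Delta_gw_m\geq\frac13\sum_{i\leq m}|\nabla_gb_i|^2+c\,\vartheta^2\sum_{i\leq m}\sum_{j,l}\frac{h_{ijl}^2}{\omega\alpha_i}. \label{Jac}
\end{equation}
\end{lemma}

\begin{proof}
If $i\neq j$ and $\alpha_i=\alpha_j$, then $h_{ijl}=0$ by Lemma \ref{angles}. Such terms are omitted below whenever their coefficients are undefined.

Step 1. We compare $\Delta_gw_m$ with a quadratic form whose coefficients are rational in the angles. Set $a_i=1/\alpha_i$ for $i\leq m$ and $a_i=0$ for $i>m$. By (\ref{lapalpha}),
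\[
\Delta_gw_m=\sum_{i,l}a_i^2h_{iil}^2+\sum_{i\neq j}\sum_l(a_i-a_j)\cot(\alpha_j-\alpha_i)h_{ijl}^2.
\]
Let $\beta=\pi-\alpha_n=\delta+\sum_{j<n}\alpha_j$. Define a symmetric array by $q_{ij}=0$ for $i,j>m$ and, for $i\leq m$,
\[
q_{ii}=\frac{2}{3\alpha_i^2},\qquad
q_{ij}=\begin{cases}1/(\alpha_i\alpha_j),&j\leq m,\ j\neq i,\\ 1/(\alpha_i(\alpha_j-\alpha_i)),&m<j<n,\\ -1/(\alpha_i(\beta+\alpha_i)),&j=n.\end{cases}
\]
Let $\kappa$ be the value of $t\cot t$ at $t=\alpha_{n-1}+\vartheta/2$, and let $\varepsilon=\vartheta^2/12$. This $t$ is at most $\min\{\pi/2,\beta\}$; in particular $\kappa\geq0$. The Taylor series of $t\cot t$ gives $(t\cot t)'\leq-2t/3$ on $(0,\pi)$. Hence
\[
\kappa+\varepsilon\leq t\cot t\leq1\quad\text{for }0<t\leq\alpha_{n-1},\qquad t\cot t\leq\kappa\quad\text{for }\beta\leq t<\pi.
\]
Use the first bound with $t=|\alpha_j-\alpha_i|$ for $i,j<n$. Use the second with $t=\beta+\alpha_i$, noting that $\cot(\alpha_n-\alpha_i)=-\cot(\beta+\alpha_i)$. We get
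\begin{equation}
\Delta_gw_m\geq\frac13\sum_{i\leq m}|\nabla_gb_i|^2+\kappa\sum_{i,j,l}q_{ij}h_{ijl}^2+\varepsilon\sum_{i,j<n}\sum_lq_{ij}h_{ijl}^2. \label{split}
\end{equation}
For $i\leq m$ and $j<n$ we have $q_{ij}\geq2/(3\omega\alpha_i)$. The symmetry of $h$ and (\ref{min}) give $\sum_{j,l}h_{ijl}^2\leq C\sum_{j<n}\sum_lh_{ijl}^2$ for each $i$. So the last term of (\ref{split}) dominates the last term of (\ref{Jac}).

Step 2. It remains to show that $\sum q_{ij}h_{ijl}^2\geq0$. This sum equals
\[
2\sum_{i<j<l}(q_{ij}+q_{il}+q_{jl})h_{ijl}^2+\sum_lS_l,\qquad S_l=q_{ll}h_{lll}^2+\sum_{j\neq l}(q_{jj}+2q_{jl})h_{jjl}^2.
\]
In the first sum, a negative entry of $q$ occurs only if $l=n$ and $i\leq m$. In that case, if $j>m$, then $q_{jn}=0$ and $q_{ij}+q_{in}\geq0$, because $\alpha_j\leq\beta$. If $j\leq m$, then
\[
q_{ij}+q_{in}+q_{jn}\geq\frac{\beta-\alpha_i-\alpha_j}{\alpha_i\alpha_j\beta}\geq0.
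\]

For $m<l<n$, no negative entry occurs in $S_l$. The hypothesis on $m$ gives $\beta\geq2\alpha_j$ for $j\leq m$. This is equivalent to $q_{jj}+2q_{jn}\geq0$, so $S_n\geq0$.

For $l\leq m$, we discard the $q_{jj}$ with $j\neq l$ and find
\[
\frac{\alpha_l}{2}S_l\geq\sum_{j<n}\frac{h_{jjl}^2}{d_j}-\frac{h_{nnl}^2}{\beta+\alpha_l},\qquad
d_j=\begin{cases}3\alpha_l,&j=l,\\ \alpha_j,&j\leq m,\ j\neq l,\\ \alpha_j-\alpha_l,&m<j<n.\end{cases}
\]
By the hypothesis on $m$ again,
\[
\sum_{j<n}d_j=\beta+\alpha_l-\big[\delta+(n-2-m)\alpha_l\big]\leq\beta+\alpha_l.
\]
Since $h_{nnl}=-\sum_{j<n}h_{jjl}$, the Cauchy--Schwarz inequality gives $S_l\geq0$.
\end{proof}

From now on, at each regular point we set
\begin{equation}
m=\begin{cases}n-1,&\alpha_{n-1}<\delta,\\ n-2,&\alpha_{n-1}\geq\delta,\end{cases}\qquad Q=\Delta_gw_m\geq0. \label{defQ}
\end{equation}
We also fix the weight $\chi(t)=\min\{1,e^{\mu t}\}$, where $\mu=1/(6\sqrt n)$.

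\begin{proposition}\label{energy}
The function $b_1$ is weakly subharmonic on $\mathfrak M$. If $f$ is locally Lipschitz and $|\nabla_gf|^2\leq3Q$ almost everywhere, then
\begin{equation}
\int\chi(f-t)|\nabla_gf|^2\varphi^2\,dv_g\leq144n\int\chi(f-t)|\nabla_g\varphi|^2\,dv_g \label{cacc}
\end{equation}
for all $t\in\mathbb R$ and all Lipschitz $\varphi$ with compact support.
\end{proposition}

\begin{proof}
The smooth symmetric matrix function $F=\ln(\omega/\arccot D^2u)$ has eigenvalues $b_1\geq\cdots\geq b_n$. So $w_j$ is the maximum of the traces of $F$ on the $j$-dimensional subspaces of $\mathbb R^n$, and is locally semiconvex. The same is then true of
\[
w=\max\{w_{n-2},\ w_{n-1}-\ln(\omega/\delta)\},
\]
where $w=w_{n-2}$ if $\delta=0$. Near a regular point, $w-w_m$ is constant.

The distributional Hessian of a semiconvex function is a measure with nonnegative singular part. By (\ref{min}) and Lemma \ref{jacobi}, it follows that $Q$ is locally integrable, and that $\Delta_gb_1\geq0$ and $\Delta_gw\geq Q$ weakly. Moreover $|\nabla_gw|^2\leq3nQ$ by (\ref{Jac}). Thus
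\[
\int Q\varphi^2dv_g\leq-2\int\varphi\langle\nabla_g\varphi,\nabla_gw\rangle_gdv_g\leq2\sqrt{3n}\int\sqrt Q\,|\varphi||\nabla_g\varphi|\,dv_g,
\]
and so $\int Q\varphi^2dv_g\leq12n\int|\nabla_g\varphi|^2dv_g$. Apply this with $\varphi\sqrt{\chi(f-t)}$ in place of $\varphi$. Since $0\leq\chi'\leq\mu\chi$, we obtain in $L^2(dv_g)$
\[
\|\sqrt\chi\,\varphi\nabla_gf\|\leq6\sqrt n\,\|\sqrt\chi\,\nabla_g\varphi\|+\tfrac12\|\sqrt\chi\,\varphi\nabla_gf\|.
\]
This is (\ref{cacc}).
\end{proof}

\subsection{Volume estimates}

We use the following fact [WdY2, Lemma 2.1]: if $d\geq2$ and $\sum_{i=1}^d\arctan\lambda_i\geq(d-2)\pi/2$, then the elementary symmetric functions of $\lambda_1,\dots,\lambda_d$ of degree at most $d-1$ are nonnegative. Writing $\lambda|i$ for the eigenvalues with $\lambda_i$ deleted, we therefore have
\begin{equation}
\sigma_k\geq0\quad(k\leq n-1),\qquad\sigma_k(\lambda|i)\geq0\quad(k\leq n-2). \label{signs}
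\end{equation}
The next lemma is a form of the classical divergence structure of $\sigma_k$.

\begin{lemma}\label{null}
Let $U\subset\mathbb R^n$ be bounded and open, $\eta\in C_0^\infty(U)$, and $k\leq n$. Suppose that $P:U\to\mathbb R^n$ is smooth, $|P|\leq1$, and $\sigma_j(DP)\geq0$ for $j<k$. Then $|\int\eta\,\sigma_k(DP)\,dx|$ is bounded in terms of $n$ and upper bounds for $\|\eta\|_{C^n}$, $\operatorname{diam}U$, and $1/\operatorname{dist}(\operatorname{supp}\eta,\partial U)$.
\end{lemma}

\begin{proof}
Cut $P$ off outside a neighborhood of $\operatorname{supp}\eta$. For small $|t|$, the map $x+tP$ is then a diffeomorphism of $\mathbb R^n$, so $\int\eta(x+tP)\det(I+tDP)\,dx$ does not depend on $t$. For $k\geq1$, its $k$-th Taylor coefficient gives
\[
\int\eta\,\sigma_k(DP)\,dx=-\sum_{j=1}^k\frac1{j!}\int D^j\eta(P,\dots,P)\,\sigma_{k-j}(DP)\,dx.
\]
Take $0\leq\tilde\eta\in C_0^\infty(U)$ equal to $1$ on $\operatorname{supp}\eta$. For the original $P$, the right side is at most $C\|\eta\|_{C^n}\sum_{j<k}\int\tilde\eta\,\sigma_j(DP)\,dx$ in absolute value. The lemma follows by induction on $k$.
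\end{proof}

The main point of the next proposition is that the bound (\ref{local}) does not involve $M$.

\begin{proposition}\label{volume}
Suppose that $u$ is defined on $B_{4\omega}$ and $|Du|\leq M$, where $M\geq1$. Then
\begin{gather}
|B_{3\omega}|_g\leq CM^n, \label{vol}\\
\int_{B_{3\omega}\cap\{|Du-a|<1\}}\tr g^{-1}\,dv_g\leq C\omega^2\qquad\text{for every }a\in\mathbb R^n. \label{local}
\end{gather}
If $\omega\geq\pi/4$, then also
\begin{equation}
\int_{B_{3\omega}}\tr g^{-1}\,dv_g\leq C(M^{n-2}+\delta M^{n-1}). \label{global}
\end{equation}
\end{proposition}

\begin{proof}
If $\omega<\pi/4$, then $D^2u>I$. So $Du$ is injective, $V\leq2^{n/2}\det D^2u$, and $|E|_g\leq2^{n/2}|Du(E)|$ for measurable $E$. As $\tr g^{-1}\leq n\omega^2$, both (\ref{vol}) and (\ref{local}) follow. Assume now that $\pi/4\leq\omega\leq\pi$.

Step 1. From $\lambda_j+\sqrt{-1}=e^{\sqrt{-1}\alpha_j}/\sin\alpha_j$ we get, as in [WdY2],
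\begin{align*}
V&=\operatorname{Re}\Big[e^{-\sqrt{-1}\omega}\prod_j(\lambda_j+\sqrt{-1})\Big],\\
V\tr g^{-1}&=-\operatorname{Im}\Big[e^{-\sqrt{-1}\omega}\sum_j\prod_{l\neq j}(\lambda_l+\sqrt{-1})\Big].
\end{align*}
So $V$ is a linear combination of $\sigma_0,\dots,\sigma_n$ with bounded constant coefficients, and by (\ref{signs})
\begin{equation}
V\tr g^{-1}\leq\sigma_{n-1}\sin\delta+C\sum_{k=0}^{n-2}\sigma_k. \label{trace}
\end{equation}
Let $0\leq\eta\in C_0^\infty(B_{4\omega})$ be a standard cut-off function equal to $1$ on $B_{3\omega}$. Lemma \ref{null} with $P=Du/M$ gives $|\int\eta\sigma_k\,dx|\leq CM^k$ for $k\leq n$. This proves (\ref{vol}) and (\ref{global}).

Step 2. We prove (\ref{local}) for $\delta=0$. Let $W=\sqrt{1+|Du-a|^2}$ and $P=(Du-a)/W$, so that $DP=W^{-1}(I-P\otimes P)D^2u$. Where $D^2u$ is diagonal, the principal minor of $(I-P\otimes P)D^2u$ with index set $J$ is $(W^{-2}+\sum_{i\notin J}P_i^2)\prod_{j\in J}\lambda_j$. Hence for $k\leq n-2$, by (\ref{signs}),
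\[
\sigma_k(DP)=W^{-k}\Big[W^{-2}\sigma_k+\sum_iP_i^2\sigma_k(\lambda|i)\Big]\geq W^{-k-2}\sigma_k\geq0.
\]
Now apply Lemma \ref{null} and (\ref{trace}). For a solution of critical phase on any bounded open set $U$, and for $U'\Subset U$, the integral
\begin{equation}
\int_{U'\cap\{|Du-a|<2\}}\tr g^{-1}\,dv_g \label{critlocal}
\end{equation}
is bounded in terms of the dimension, $\operatorname{diam}U$, and $1/\operatorname{dist}(U',\partial U)$.

Step 3. If $\delta>0$, then $\tilde u(x,x_0)=u(x)+\frac12x_0^2\cot\delta$ has critical phase on $B_{4\omega}\times(-2,2)\subset\mathbb R^{n+1}$. Its gradient graph is the Riemannian product of $\mathfrak M$ and a segment, and $\tr\tilde g^{-1}\geq\tr g^{-1}$. The part $|x_0|<\sin\delta$ of the segment has length $2$, and $|\partial_{x_0}\tilde u|\leq1$ on it. So the bound on (\ref{critlocal}) for $\tilde u$, with $U'=B_{3\omega}\times(-1,1)$ and center $(a,0)$, gives (\ref{local}).
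\end{proof}

\subsection{Sobolev inequality}

We will compress $\mathfrak M$ vertically, and this destroys minimality. The Sobolev inequality survives as long as the graph is almost calibrated. The observation is known; see Neves [N].

\begin{lemma}\label{sobolev}
Let $\hat u$ be smooth on an open set $U\subset\mathbb R^n$, with angles $\hat\alpha_i$ and metric $\hat g=I+(D^2\hat u)^2$. Suppose that $|\sum\hat\alpha_i-\omega_0|\leq\pi/3$ on $U$ for a constant $\omega_0$. Then every Lipschitz function $\varphi$ with compact support in $U$ satisfies
\begin{equation}
\Big(\int|\varphi|^{\frac n{n-1}}dv_{\hat g}\Big)^{\frac{n-1}n}\leq C\int|\nabla_{\hat g}\varphi|\,dv_{\hat g}. \label{sob}
\end{equation}
\end{lemma}

\begin{proof}
The constant form $\Omega=\operatorname{Re}[e^{-\sqrt{-1}\omega_0}\bigwedge_j(dy_j+\sqrt{-1}\,dx_j)]$ restricts on the graph $y=D\hat u$ to $\cos(\sum\hat\alpha_i-\omega_0)\,dv_{\hat g}\geq\frac12dv_{\hat g}$. Let $E$ be a smooth compact domain in the graph. By the Federer--Fleming isoperimetric inequality [FF], $\partial E$ bounds a compactly supported integral current $S$ in $\mathbb R^{2n}$ of mass at most $C|\partial E|^{n/(n-1)}$, where $|\partial E|$ is the area of $\partial E$. As $\Omega$ is exact,
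\[
|E|_{\hat g}\leq2\int_E\Omega=2S(\Omega)\leq C|\partial E|^{n/(n-1)}.
\]
The coarea formula turns this into (\ref{sob}) in the usual way.
\end{proof}

\section{Proof of Theorem \ref{main}}

Step 1. We reduce the theorem to the following claim. \emph{There are constants $L_0\geq\Lambda\geq1$, depending only on $n$, such that no solution on $B_{4\omega}$ satisfies}
\begin{equation}
Du(0)=0,\qquad b_1(0)=L\geq L_0,\qquad b_1\leq2L,\qquad|Du|\leq M:=L/\Lambda. \label{bad}
\end{equation}

Assume the claim, and let $u$ be as in Theorem \ref{main}. After shrinking $R$ we may suppose that $u$ is smooth on $\overline{B_R}$. Let $(R-|x|)b_1(x)$ attain its maximum at $x^*$. Put $r=(R-|x^*|)/2$ and $L=b_1(x^*)$, so that $b_1\leq2L$ on $B_r(x^*)$. The function
\[
\Big(\frac{4\omega}r\Big)^2u\Big(x^*+\frac{r}{4\omega}x\Big)-\frac{4\omega}rDu(x^*)\cdot x
\]
solves (\ref{sLag}) on $B_{4\omega}$, and its gradient is at most $8\omega\sup_{B_R}|Du|/r$. By the claim, $L\leq L_0+8\Lambda\omega\sup_{B_R}|Du|/r$. Hence
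\[
b_1(0)\leq2rL/R\leq L_0+16\Lambda\omega\sup_{B_R}|Du|/R,
\]
and (\ref{basic}) gives (\ref{est}). If $\omega\geq\pi/4$, then (\ref{est2}) is immediate. If $\omega<\pi/4$, then $D^2u\geq(\cot\omega)I$ gives $\sup_{B_R}|Du|/R\geq\cot\omega\geq1/(2\omega)$, and (\ref{est2}) follows as well.

For the rest of the proof we assume (\ref{bad}) and look for a contradiction. The constants $C$ and $c$ will not depend on $\Lambda$ or $L$. We first fix $\Lambda$ large in terms of $n$, and then $L_0$ large in terms of $n$ and $\Lambda$. Inequalities that hold for all large $L$ are used without further comment.

\medskip
Step 2. We find a gap in the spectrum on a set of definite volume. Let
\[
\mathfrak B_r=\{x\in B_{4\omega}:|x|^2+|Du(x)|^2<r^2\}.
\]
Then $\mathfrak B_1\subset B_{2\omega}$. This is clear if $\omega\geq\pi/4$, and otherwise it follows from $|x|\leq|Du(x)|\tan\omega$. The function $(b_1-L/2)^+$ is subharmonic by Proposition \ref{energy}. The mean value inequality of Michael and Simon [MS, Theorem 3.4] gives
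\[
\frac L2\leq C\int_{\mathfrak B_{1/4}}(b_1-L/2)^+dv_g\leq CL\,\big|\{b_1>L/2\}\cap\mathfrak B_{1/4}\big|_g.
\]
Consider the $n-1$ disjoint intervals $(s,10s)$ with $s=10^{-j}L/2$, $1\leq j\leq n-1$. At a point of the last set, $b_1$ lies above all of them, and $b_n\leq\ln n$ lies below all of them. So one of these intervals contains none of the $b_i$. Therefore there are a number $s\in[10^{-n}L,L]$, an index $1\leq k\leq n-1$, and a set $G\subset\mathfrak B_{1/4}$ such that
\begin{equation}
|G|_g\geq c,\qquad b_k\geq10s\quad\text{and}\quad b_{k+1}\leq s\quad\text{on }G. \label{gap}
\end{equation}

\medskip
Step 3. We carry out the De Giorgi iteration, in a form that covers both of the cases to come. Let $1\leq K\leq L$, and let $\hat g=I+K^{-2}(D^2u)^2$ be the metric on the gradient graph of $u/K$. Let $f$ and $\rho$ be locally Lipschitz functions on $B_{4\omega}$ with
\[
|\nabla_gf|^2\leq3Q,\qquad|\nabla_{\hat g}\rho|\leq1,\qquad\{\rho<1\}\subset B_{2\omega}.
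\]
Set $E_t=\{f>ts,\ \rho<1-t\}$ and $\mathcal V(t)=|E_t|_{\hat g}$.

\begin{proposition}\label{DG}
Suppose that (\ref{sob}) holds on $U=\{f>0\}$, and that on this set
\begin{equation}
\begin{aligned}
s^{-2}|\nabla_{\hat g}f|^2dv_{\hat g}&\leq CK^{2-n}|\nabla_gf|^2dv_g,\\
K^{2-n}|\nabla_g\rho|^2dv_g&\leq C\,dv_{\hat g}.
\end{aligned}\label{compare}
\end{equation}
There is $\varepsilon_0=\varepsilon_0(n)\in(0,1)$ such that, for large $L$,
\[
\mathcal V(1/4)\leq\varepsilon_0\qquad\text{implies}\qquad\mathcal V(3/4)\leq L^{-n^2}.
\]
\end{proposition}

\begin{proof}
Let $1/4\leq t\leq3/4$ and $0<h\leq1/8$. We use (\ref{cacc}) at the level $ts$, with $\varphi=\min\{1,(1-t+h-\rho)^+/h\}$. This gives
\[
\int_{E_t}|\nabla_gf|^2dv_g\leq\frac C{h^2}\int_{\{\rho<1-t+h\}}\chi(f-ts)|\nabla_g\rho|^2dv_g.
\]
On the part of the last domain outside $E_{t-h}$, we have $\chi(f-ts)\leq e^{-\mu hs}$. Also $|\nabla_g\rho|\leq1$, because $g\geq\hat g$. So (\ref{compare}) and (\ref{vol}) yield
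\[
\int_{E_t}s^{-2}|\nabla_{\hat g}f|^2dv_{\hat g}\leq\frac C{h^2}\big[\mathcal V(t-h)+L^ne^{-\mu hs}\big].
\]
The function $\min\{1,(\min\{f/s,1-\rho\}-t)^+/h\}$ has compact support in $\{f>0\}$. Applying (\ref{sob}) to it, we get
\begin{equation}
\mathcal V(t+h)^{\frac{n-1}n}\leq\frac Ch\int_{E_t}\Big(1+\frac{|\nabla_{\hat g}f|}s\Big)dv_{\hat g}\leq\frac C{h^3}\big[\mathcal V(t-h)+L^ne^{-\mu hs}\big]. \label{recur}
\end{equation}

Let $t_j=3/4-2^{-j-1}$, and let $J$ be the first integer with $2^J\geq\sqrt L$. We show by induction that $\mathcal V(t_j)\leq\varepsilon_02^{-2n^2j}$ for $0\leq j\leq J$. The case $j=0$ is the assumption. For $j<J$, take $h=2^{-j-3}$ and $t=t_j+h$ in (\ref{recur}). Then $hs\geq c\sqrt L$, so
\[
L^ne^{-\mu hs}\leq\varepsilon_0L^{-n^2}\leq\varepsilon_02^{-2n^2j}.
\]
Since $(2n^2-3)n/(n-1)\geq2n^2$, we obtain
\[
\mathcal V(t_{j+1})\leq\big(C\varepsilon_02^{-(2n^2-3)j}\big)^{\frac n{n-1}}\leq C\varepsilon_0^{\frac n{n-1}}2^{-2n^2j}\leq\varepsilon_02^{-2n^2(j+1)},
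\]
provided $\varepsilon_0$ is small in terms of $n$. Finally, $\mathcal V(3/4)\leq\mathcal V(t_J)\leq L^{-n^2}$.
\end{proof}

Step 4. We rule out the case
\begin{equation}
k\geq n-2\qquad\text{and}\qquad\delta<\omega e^{-s}. \label{caseA}
\end{equation}
Here $\omega$ is close to $\pi$. Take
\[
K=s,\qquad\rho=|x|,\qquad f=\min\{s,(b_{n-2}-s)^+\}.
\]
Then $|\nabla_gf|^2\leq3Q$ by (\ref{Jac}), and $f=s$ on $G$. On $\{f>0\}$ we have
\begin{equation}
\alpha_1,\dots,\alpha_{n-2}\leq\pi e^{-s},\qquad0\leq\pi-\alpha_n-\alpha_{n-1}\leq Ce^{-s}. \label{tiny}
\end{equation}
The angles of $u/K$ are $\hat\alpha_i=\arccot(K^{-1}\cot\alpha_i)$. The map $\alpha\mapsto\hat\alpha$ is $K$-Lipschitz on $[0,\pi]$, fixes $0$, and commutes with $\alpha\mapsto\pi-\alpha$. Hence $|\sum\hat\alpha_i-\pi|\leq CKe^{-s}\leq\pi/3$ on $\{f>0\}$, and Lemma \ref{sobolev} gives (\ref{sob}) there.

The eigenvalues of $\hat g$ relative to $g$ are $r_i^2=\sin^2\alpha_i+K^{-2}\cos^2\alpha_i$. In particular $\hat g\geq K^{-2}g$, and $r_i$ is comparable to $\sin\alpha_i+K^{-1}$. By (\ref{tiny}), on $\{f>0\}$ the numbers $r_1,\dots,r_{n-2}$ are comparable to $K^{-1}$, while $r_{n-1}^2$ and $r_n^2$ are both comparable to $\tr g^{-1}+K^{-2}$. Thus on $\{f>0\}$
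\begin{equation}
c\,dv_{\hat g}\leq K^{2-n}\big(\tr g^{-1}+K^{-2}\big)\,dv_g\leq C\,dv_{\hat g}. \label{measures}
\end{equation}
As $|\nabla_{\hat g}f|\leq s|\nabla_gf|$ and $|\nabla_g\rho|^2\leq\tr g^{-1}\leq n$, both inequalities in (\ref{compare}) follow.

Next, $M/K\leq10^n/\Lambda$ and $\delta M\leq1$. So (\ref{measures}), (\ref{global}) and (\ref{vol}) give
\[
\mathcal V(1/4)\leq C\big[(M/K)^{n-2}+(M/K)^n\big]\leq C/\Lambda\leq\varepsilon_0
\]
for large $\Lambda$. Since $G\subset E_{3/4}$, Proposition \ref{DG} yields
\[
cL^{-n}\leq K^{-n}|G|_g\leq\mathcal V(3/4)\leq L^{-n^2}.
\]
This is impossible for large $L$.

\medskip
Step 5. We are left with the case
\begin{equation}
k\leq n-3\qquad\text{or}\qquad\delta\geq\omega e^{-s}. \label{caseB}
\end{equation}
In this step we construct $f$. Let $\Pi$ be the projection in Lemma \ref{angles}; it is smooth on $\{b_k>b_{k+1}\}$. Put $\tau=L^{-n-1}$. The unit sphere of $\mathbb R^n$ has a $\tau$-net of at most $C\tau^{1-n}$ points. So there is a fixed unit vector $\xi$ for which
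\begin{equation}
G'=G\cap\{|\xi-\Pi\xi|\leq\tau\}\qquad\text{satisfies}\qquad|G'|_g\geq c\tau^{n-1}=cL^{1-n^2}. \label{Gprime}
\end{equation}
Define
\[
f=\Big[\min\Big\{s,\ \ b_k-9s,\ \ 2s-b_{k+1},\ \ s\Big(2-\frac{|\xi-\Pi\xi|}\tau\Big)\Big\}\Big]^+.
\]
This function vanishes where $b_k-b_{k+1}\leq7s$, so it extends by zero to a locally Lipschitz function on $B_{4\omega}$. It equals $s$ on $G'$. On $\{f>0\}$ we have
\begin{equation}
\alpha_k<\omega e^{-9s},\qquad\alpha_{k+1}>\omega e^{-2s},\qquad|\xi-\Pi\xi|<2\tau,\qquad\vartheta\geq e^{-2s}. \label{onf}
\end{equation}
For the last inequality, note that $\vartheta\geq\delta>1$ if $\omega\leq1$. If $\omega>1$, then (\ref{caseB}) gives $\vartheta\geq\alpha_{k+1}$ or $\vartheta\geq\omega e^{-s}$.

We check that $|\nabla_gf|^2\leq3Q$ almost everywhere. First, with $m$ as in (\ref{defQ}),
\[
\text{if }i\in\{k,k+1\}\text{ and }b_i>s,\text{ then }i\leq m.
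\]
This is clear when $k\leq n-3$. Otherwise $\alpha_i<\omega e^{-s}\leq\delta$, and $i\neq n$ by (\ref{basic}), so again $i\leq m$.

Almost everywhere, either $\nabla_gf=0$, or $0<f<s$ and $f$ agrees to first order with one of the last three functions in its definition. For $b_k-9s$ we then have $b_k>s$, and for $2s-b_{k+1}$ we have $b_{k+1}>s$. In both cases (\ref{Jac}) gives the desired bound. For the last function, let $i\leq k<j$. By (\ref{onf}),
\[
\tfrac12\omega e^{-2s}\leq\alpha_j-\alpha_i\leq\pi-\vartheta\leq\pi-e^{-2s},
\]
so $\sin(\alpha_j-\alpha_i)\geq c\,\omega e^{-2s}$. Since $k\leq m$, formula (\ref{gradPi}) and the remainder term in (\ref{Jac}) give
\[
|\nabla_g\Pi|^2\leq\frac{Ce^{4s}}{\omega^2}\sum_{i\leq k}\sum_{j,l}h_{ijl}^2\leq\frac{Ce^{4s}}{\omega^2}\cdot\frac{\omega\alpha_k}{\vartheta^2}\,Q\leq Ce^{-s}Q.
\]
Hence $|\nabla_gf|^2\leq Cs^2\tau^{-2}e^{-s}Q\leq3Q$ in this case too.

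\medskip
Step 6. We show that $\{f>s/4\}\cap\mathfrak B_1$ has small volume, by sliding a test function in the direction $Z=(0,\xi)\in\mathbb R^n\times\mathbb R^n$.

The part of $Z$ tangent to $\mathfrak M$ is $Z^\top=\nabla_g(\xi\cdot Du)$, which is divergence free by (\ref{min}). In an eigenbasis of $D^2u$, the normal part satisfies $|Z^\perp|^2=\sum_i\xi_i^2\sin^2\alpha_i$. By (\ref{onf}),
\begin{equation}
|Z^\perp|\leq\omega\quad\text{everywhere},\qquad|Z^\perp|\leq\alpha_k+2\omega\tau\leq3\omega\tau\quad\text{on }\{f>0\}. \label{normal}
\end{equation}
Choose $\zeta\in C_0^\infty(B_{3\omega})$ with $0\leq\zeta\leq1$, $\zeta=1$ on $B_{2\omega}$, and $|D\zeta|\leq2/\omega$. Let $\psi(y)=\exp(-\sqrt{1+|y|^2})$, so that $|D\psi|\leq\psi$. For $0\leq t\leq2M$, set
\[
\Phi_t(x,y)=\zeta(x)\psi(y-t\xi),\qquad\varphi_t(x)=\Phi_t(x,Du(x)).
\]
Let $A=288n+1$, $\ell(t)=M+A(2M-t)$, and $\gamma(z)=\int_{-\infty}^z\chi\geq z^+$. We consider
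\[
H(t)=\int\gamma(f-\ell(t))\,\varphi_t^2\,dv_g,\qquad N(t)=\int\chi(f-\ell(t))\,\varphi_t^2\,dv_g.
\]

On $B_{3\omega}$ we have $|\nabla_g\varphi_t|^2\leq2\varphi_t^2+8\omega^{-2}\psi^2(Du-t\xi)\tr g^{-1}$. Cover the $y$-space by unit balls centered on a lattice, and apply (\ref{local}) to each. As $\psi$ decays exponentially, the integral of the last term over $B_{3\omega}$ is at most $C$. So (\ref{cacc}) gives
\begin{equation}
\int\chi(f-\ell)|\nabla_gf|^2\varphi_t^2\,dv_g\leq288n\,N(t)+C. \label{slideenergy}
\end{equation}

Now $\partial_t\varphi_t^2=-\langle Z^\top,\nabla_g\varphi_t^2\rangle_g-Z^\perp\cdot D(\Phi_t^2)$, where $D(\Phi_t^2)$ is the gradient in $\mathbb R^{2n}$. Integrating by parts, we find
\begin{align*}
H'(t)=AN(t)&+\int\chi(f-\ell)\langle Z^\top,\nabla_gf\rangle_g\,\varphi_t^2\,dv_g\\
&-\int\gamma(f-\ell)\,Z^\perp\cdot D(\Phi_t^2)\,dv_g.
\end{align*}
Here $|D(\Phi_t^2)|\leq C/\omega$ and $\gamma(f-\ell)\leq CL$. On $\{f=0\}$ we have the better bound $\gamma(f-\ell)\leq Ce^{-\mu M}$, because $\ell\geq M$. By (\ref{normal}) and (\ref{vol}), the last integral is at most $C(L\tau+e^{-\mu M})M^n\leq C$ in absolute value. In the other integral we use $|\langle Z^\top,\nabla_gf\rangle_g|\leq1+|\nabla_gf|^2$ and (\ref{slideenergy}). The result is
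\[
H'(t)\geq(A-1-288n)N(t)-C=-C.
\]

At $t=2M$ we have $|Du-t\xi|\geq M$. Since $M=L/\Lambda$ with $\Lambda$ fixed, it follows that $H(2M)\leq CLe^{-2M}M^n\leq1$ for large $L$. Therefore
\[
H(0)\leq CM.
\]
For large $\Lambda$ we have $\ell(0)=(2A+1)M\leq s/8$. So $\gamma(f-\ell(0))\geq s/8$ and $\varphi_0\geq e^{-2}$ on $\{f>s/4\}\cap\mathfrak B_1$. We conclude that
\begin{equation}
\big|\{f>s/4\}\cap\mathfrak B_1\big|_g\leq CM/s\leq C/\Lambda. \label{small}
\end{equation}

\medskip
Step 7. We apply Proposition \ref{DG} to this $f$, with $K=1$ and $\rho=|(x,Du)|$. Now $\hat g=g$, so (\ref{compare}) is trivial and (\ref{sob}) holds by Lemma \ref{sobolev}. For large $\Lambda$, (\ref{small}) gives $\mathcal V(1/4)\leq\varepsilon_0$. Since $G'\subset E_{3/4}$, we obtain from (\ref{Gprime})
\[
cL^{1-n^2}\leq|G'|_g\leq\mathcal V(3/4)\leq L^{-n^2},
\]
which is impossible for large $L$. Thus neither (\ref{caseA}) nor (\ref{caseB}) can occur. This proves the claim of Step 1, and with it Theorem \ref{main}. \qed

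\section{Proof of Theorem \ref{sharp}}

Following [MSh], we take the partial Legendre transform in $t$ of the small harmonic function $\varepsilon\cosh t\cos x_2$, where $\varepsilon=e^{-T}$. For $|x_1|,|x_2|\leq1$, it is
\[
v=x_1\arsinh\frac{x_1}{\varepsilon\cos x_2}-r,\qquad r=\sqrt{x_1^2+\varepsilon^2\cos^2x_2}.
\]
Its derivatives are
\begin{gather*}
v_1=\arsinh\frac{x_1}{\varepsilon\cos x_2},\qquad v_2=r\tan x_2,\\
v_{11}=\frac1r,\qquad v_{12}=\frac{x_1\tan x_2}r,\qquad v_{22}=\frac r{\cos^2x_2}-\frac{\varepsilon^2\sin^2x_2}r.
\end{gather*}
Hence $\det D^2v=1$, $D^2v>0$, $v_{11}(0)=e^T$, and $|Dv|\leq CT$. Set
\[
u=\frac{v(x_1,x_2)}{\sin(\omega/2)}+\frac{x_1^2+x_2^2}2\cot\frac\omega2+\frac{x_3^2+\cdots+x_n^2}2\cot\frac{\omega}{2(n-2)}.
\]
The eigenvalues $\lambda,\lambda'$ of the upper left $2\times2$ block of $D^2u$ are positive, and
\[
\Big(\lambda-\cot\frac\omega2\Big)\Big(\lambda'-\cot\frac\omega2\Big)=\frac1{\sin^2(\omega/2)},\qquad\text{that is,}\qquad\frac{\lambda\lambda'-1}{\lambda+\lambda'}=\cot\frac\omega2.
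\]
So $\arccot\lambda+\arccot\lambda'=\omega/2$. The other $n-2$ angles also add up to $\omega/2$, and thus $u$ solves (\ref{sLag}). Finally, $|Du|\leq CT/\omega$ on $B_1$, and $u_{11}(0)\geq e^T/\sin(\omega/2)\geq e^T/\omega$. \qed

\begin{thebibliography}{WdY2}

\bibitem[BDM]{BDM} E. Bombieri, E. De Giorgi, and M. Miranda, \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. 32 (1969), 255--267.

\bibitem[CWY]{CWY} J. Chen, M. Warren, and Y. Yuan, \emph{A priori estimate for convex solutions to special Lagrangian equations and its application}, Comm. Pure Appl. Math. 62 (2009), 583--595.

\bibitem[D]{D} Q. Ding, \emph{Liouville type theorems and Hessian estimates for special Lagrangian equations}, Math. Ann. 386 (2023); arXiv:1912.00604.

\bibitem[FF]{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.

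\bibitem[F]{F} R. Finn, \emph{New estimates for equations of minimal surface type}, Arch. Rational Mech. Anal. 14 (1963), 337--375.

\bibitem[HL]{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem[H]{H} E. Heinz, \emph{On elliptic Monge--Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. 7 (1959), 1--52.

\bibitem[L]{L} C. Li, \emph{A compactness approach to Hessian estimates for special Lagrangian equations with supercritical phase}, Nonlinear Anal. 187 (2019), 434--437.

\bibitem[MS]{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem[MSh]{MSh} C. Mooney and R. Shankar, \emph{Semi-convex viscosity solutions of the special Lagrangian equation}, arXiv:2510.17202.

\bibitem[M]{M} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. 80 (1958), 198--218.

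\bibitem[NV]{NV} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 1179--1188.

\bibitem[N]{N} A. Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. 168 (2007), 449--484.

\bibitem[S]{S} R. Shankar, \emph{Hessian estimates for special Lagrangian equation by doubling}, arXiv:2401.01034.

\bibitem[WdY1]{WdY1} D. Wang and Y. Yuan, \emph{Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems}, Amer. J. Math. 135 (2013), 1157--1177.

\bibitem[WdY2]{WdY2} D. Wang and Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. 136 (2014), 481--499.

\bibitem[WY1]{WY1} M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. 62 (2009), 305--321.

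\bibitem[WY2]{WY2} M. Warren and Y. Yuan, \emph{Explicit gradient estimates for minimal Lagrangian surfaces of dimension two}, Math. Z. 262 (2009), 867--879.

\bibitem[WY3]{WY3} M. Warren and Y. Yuan, \emph{Hessian and gradient estimates for three dimensional special Lagrangian equations with large phase}, Amer. J. Math. 132 (2010), 751--770.

\end{thebibliography}
\end{document}
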